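\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}

\title{Multiscale information percolation and\\ the critical phase of discrete synchronization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The information-percolation method rules out reconstruction by replacing each noisy observation with an erasure. We apply this comparison to a different object, the constraint that a label be an integer, and repeat it at every length scale. It follows that on any graph of at most quadratic volume growth, discrete labels fluctuate logarithmically, like continuous ones, once the second differences of the negative edge log-likelihoods have a small upper bound. No planarity, periodicity, symmetry, convexity or analyticity is required.

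Three applications are given. For large $q$, synchronization over $\ZZ/q\ZZ$ on the square grid has at least two phase transitions, and between them information decays as a power of the distance. The qudit surface code need not have a sharp decoding threshold. Integer-valued height functions are logarithmically delocalized at high temperature for a general class of potentials, on all such graphs and under all boundary conditions. The method also gives a short proof of the Fr\"ohlich--Spencer theorem on the Kosterlitz--Thouless transition.
\end{abstract}

\tableofcontents

\section{Introduction}

In group synchronization one observes noisy differences of hidden labels along the edges of a graph, and asks whether distant labels can be related to each other. Polyanskiy and Wu~\cite{PW}, and independently Abbe and Boix~\cite{AB}, bounded the information between distant labels by a connection probability in bond percolation. Their motivating example was the square grid. There, Abbe, Massouli\'e, Montanari, Sly and Srivastava~\cite{AMMSS} had shown that $\ZZ_2$ labels can be recovered at low noise, while $\mathrm{SO}(2)$ labels cannot be recovered under any smooth noise. For finite groups these results suggest the picture familiar from percolation: recovery below one critical noise level, and exponential loss of information above it.

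We show that this picture fails for large cyclic groups. Let the labels lie in $\ZZ_q=\ZZ/q\ZZ$, and let each difference be observed in Gaussian noise of standard deviation $\sigma$. The percolation of~\cite{PW} is subcritical only when $\sigma$ is at least of order $q$. We prove that recovery is already impossible when $\sigma$ exceeds an absolute constant. Moreover, in the whole range $C\le\sigma\le cq$, the information at distance $n$ decays like $n^{-\Theta(\sigma^2/q^2)}$ (Theorem~\ref{thm:three}). A phase of this kind was predicted for qudit toric codes in~\cite{VL}; see also the threshold estimates in~\cite{MT}. For the clock model without disorder it is a theorem of Fr\"ohlich and Spencer~\cite{FS}.

The main result, Theorem~\ref{thm:main}, holds for every realization of the observations, so it is a statement about arbitrary discrete gradient models. The idea is as follows. A sum over an integer label is close to an integral, so with high probability the integrality of that label can be \emph{erased}. If the erasure fails, we reveal all label differences in a neighborhood and try again on a larger scale. Under quadratic growth each attempt fails with a small probability that does not depend on the scale. The surviving constraints then form a subcritical multiscale percolation, and what remains is a model with real labels.

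Section~\ref{sec:basic} proves the bound for integer labels and two terminals. Section~\ref{sec:general} extends it to cyclic labels and to a distant boundary. Section~\ref{sec:app} treats height functions, spin models, synchronization and the surface code. The achievability statements use a decoder described in Appendix~\ref{app:decoder}. Appendix~\ref{app:compare} relates the results to~\cite{FS} and later work, and lists the borrowed ideas.

\section{Multiscale bound (basic version)}\label{sec:basic}

Graphs are simple and each edge has an arbitrary orientation. For $\phi\in\RR^V$ and $e=(u,v)$ put $\nabla\phi_e=\phi_v-\phi_u$ and $\En(\phi)=\sum_e(\nabla\phi_e)^2$. Let $d$ be the graph distance and $B(v,r)$ the closed ball. A graph has \emph{$M$-quadratic growth} if
\[
|B(v,r)|\le Mr^2\qquad\text{for all $v$ and all $r\ge1$.}
\]
This property passes to subgraphs and bounds the degrees by $M$. The positive constants $c,C,\kappa_0$ depend only on $M$ and may change from line to line. Logarithms are natural.

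A positive function $w$ on $\ZZ$ or $\ZZ_q$ has \emph{curvature at most $\kappa$} if
\[
w(x)^2\le e^{\kappa}\,w(x-1)\,w(x+1)\qquad\text{for all }x.
\]
This holds, for instance, if $w$ extends to $\RR$ with $(-\log w)''\le\kappa$. The bound is preserved by shifts and by positive scalings. By Cauchy--Schwarz it is also preserved by sums, hence by mixtures and by periodization.

In this section $G=(V,E)$ is finite, and $T_0,T_1\subset V$ are disjoint sets of \emph{terminals}, each meeting every component of $G$. Every edge carries a summable weight $w_e:\ZZ\to(0,\infty)$. Define
\begin{equation}\label{eq:Z}
Z(m)=\sum_{\substack{\phi\in\ZZ^V\\ \phi|_{T_0}=0,\ \phi|_{T_1}=m}}\ \prod_{e\in E}w_e(\nabla\phi_e),
\qquad\qquad D(v)=d(v,T_0)+d(v,T_1).
\end{equation}
Summing along a spanning forest rooted at $T_0$ shows that $\sum_mZ(m)<\infty$. In a reconstruction problem, $w_e$ is the likelihood of the observation on $e$, and $Z$ is proportional to the posterior law of the difference between the terminals.

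\begin{theorem}\label{thm:main}
Suppose that $G$ has $M$-quadratic growth and that $|\{v:D(v)\le r\}|\le Mr^2$ for all $r\ge1$. If every $w_e$ has curvature at most $\kappa$, where $0<\kappa\le\kappa_0$, then $Z$ has curvature at most
\[
C\kappa\Big(1+\sum_{v\in V}D(v)^{-2}\Big).
\]
\end{theorem}

\begin{remark}\label{rem:shift}
The weights may differ from edge to edge, and need be neither even nor log-concave. In particular, non-constant prescribed values on the terminals are allowed, since they can be absorbed by shifting the weights.
\end{remark}

\subsection{Tightness on the square grid}

Take $w_e(x)=e^{-\kappa x^2/2}$. With real labels, $Z$ would be a Gaussian of curvature $\kappa$ times the effective conductance between $T_0$ and $T_1$. For opposite sides of an $n\times n$ square, this conductance and $\sum_vD(v)^{-2}$ are both of order one. So the theorem says that integrality changes the curvature by at most a constant factor, uniformly in $n$.

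The order cannot be improved. A centered discrete Gaussian has variance no larger than its continuous counterpart (see e.g.~\cite{KP}), so by Lemma~\ref{lem:fourier} below the curvature of $Z$ is at least $c\kappa$. Smallness of $\kappa$ is needed too: for large $\kappa$, the Peierls argument makes $Z(1)/Z(0)$ exponentially small in $n$.

\subsection{Erasing one constraint}

Extend $U_e=-\log w_e$ to $\RR$ so that $U_e(x)-\kappa x^2/2$ is linear between consecutive integers. That function is then concave. With $H(\phi)=\sum_eU_e(\nabla\phi_e)$ we obtain, for all $\phi,b\in\RR^V$, that
\begin{equation}\label{eq:concave}
t\mapsto H(\phi+tb)-\tfrac12\kappa\,\En(b)\,t^2\quad\text{is concave.}
\end{equation}

Given a set $F\subset E$ of \emph{frozen} edges and a set $S\subset V\setminus(T_0\cup T_1)$ of \emph{constrained} vertices, let
\[
\Gamma(F,S)=\big\{h\in\RR^V:\ h|_{T_0}=0,\ \ h|_{T_1}\text{ is an integer constant},\ \ \nabla h|_F=0,\ \ h_v\in\ZZ\ \ \forall v\in S\big\}.
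\]
This closed group is a product of copies of $\ZZ$ and $\RR$. Call a random $\phi$ an \emph{$(F,S)$-field} if it lives on a coset of $\Gamma(F,S)$ and has density proportional to $e^{-H}$ with respect to Haar measure.

We use two operations. To \emph{freeze} a set of edges $F'$ is to reveal $\nabla\phi_e$ for $e\in F'$. This reveals exactly the coset of the subgroup $\Gamma(F\cup F',S)$. So, given the revealed values, an $(F,S)$-field becomes an $(F\cup F',S)$-field. The second operation is erasure.

\begin{lemma}\label{lem:erase}
Let $\phi$ be an $(F,S)$-field, and let $Q\subset S$ be a nonempty set within one component of $(V,F)$. Let $b\in\RR^V$ satisfy
\[
b=1\text{ on }Q,\qquad b=0\text{ on }(S\setminus Q)\cup T_0\cup T_1,\qquad \nabla b=0\text{ on }F.
\]
Let $\xi$ be an independent uniform variable on $[0,1]$. There is a random update of $\phi$, which either succeeds or fails and does not change $\phi$ on the terminals, such that:
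\begin{enumerate}
\item it succeeds whenever $\xi\le1-\kappa\En(b)/4$;
\item given success, the new $\phi$ is an $(F,S\setminus Q)$-field;
\item given failure, freezing any set $F'\supset\{e:\nabla b_e\neq0\}$ yields an $(F\cup F',S)$-field.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=\kappa\En(b)$ and $f(t)=e^{-H(\phi+tb)}$. By~\eqref{eq:concave} and the AM--GM inequality, for $j\in\ZZ$,
\begin{align*}
f(j+t)&\le e^{\alpha/8}\big((1-t)f(j)+tf(j+1)\big), && 0\le t\le1,\\
f(j)&\le e^{\alpha/8}\,\tfrac12\big(f(j-t)+f(j+t)\big), && |t|\le\tfrac12 .
\end{align*}
Integrating in $t$ and summing in $j$ gives
\[
\pi(\phi):=e^{-\alpha/8}\,\frac{\int_\RR f(t)\,dt}{\sum_{j\in\ZZ}f(j)}\in[e^{-\alpha/4},1].
\]
Declare success if $\xi\le\pi(\phi)$, which gives the first claim. On success, replace $\phi$ by $\phi+tb$, with $t$ drawn from the density proportional to $f$. On failure, keep $\phi$.

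Let $\Gamma'=\{h\in\Gamma(F,S):h|_Q=0\}$. A function with zero gradient on $F$ is constant on $Q$. Therefore
\[
\Gamma(F,S)=\Gamma'\oplus\ZZ b,\qquad \Gamma(F,S\setminus Q)=\Gamma'\oplus\RR b .
\]
Each coset of $\ZZ b$ has unnormalized mass $\sum_jf(j)$, and $\pi$ is constant on it. A successful update turns this mass into the measure $e^{-\alpha/8}f(t)\,dt$ on the corresponding line. The factor $e^{-\alpha/8}$ is the same for all lines, which proves the second claim.

On failure, the density of $\phi$ is multiplied by $1-\pi(\phi)$. This factor depends only on the values $\nabla\phi_e$ with $\nabla b_e\neq0$, so it is constant once $F'$ is frozen.
\end{proof}

\subsection{Erasing at all scales}

Fix an integer $J_1\ge4$ with $5^{J_1}\ge2M$, and put $J_{k+1}=\lfloor3J_k/2\rfloor$. For $k\ge1$ let
\[
L_k=5^{J_k},\qquad r_k=L_k^8,\qquad t_k=L_k^9,\qquad s_k=L_k^{10},
\]
and let $t_0=0$. Then $L_k^{11/8}\le L_{k+1}\le L_k^{3/2}$, and hence $r_{k+1}\ge625\,s_k$.

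The procedure below freezes balls $B(x,t_k)$, called \emph{blobs of level $k$}. The centers of distinct blobs of level $k$ will be more than $s_k$ apart. Let $d_k$ be the path pseudo-distance in which an edge has length $0$ if it lies in a blob of level at most $k$, and length $1$ otherwise. Thus $d_0=d$. The separation of the centers is enough to keep $d_k$ comparable to $d$.

\begin{lemma}\label{lem:metric}
For all $k\ge0$ and all vertices $u,v$, we have $d(u,v)\le2d_k(u,v)+3t_k$.
\end{lemma}

\begin{proof}
We show by induction that $d\le a_kd_k+3t_k$, where $a_k=\prod_{i=1}^k(1-3/L_i)^{-1}\le2$. Take a $d_k$-geodesic $\gamma$ from $u$ to $v$, and write $|\cdot|$ for $d_k$-length. If $\gamma$ meets no blob of level $k$, the induction hypothesis applies directly.

Otherwise follow $\gamma$, and whenever it enters a blob of level $k$, jump to its last visit to that blob. This leaves pieces $\gamma_0,\dots,\gamma_m$ that use no edge of a level-$k$ blob. They are separated by $m$ jumps, each of distance at most $2t_k$. The distance $\ell_i$ between the ends of $\gamma_i$ satisfies $\ell_i\le a_{k-1}|\gamma_i|+3t_{k-1}$.

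For $0<i<m$ the piece $\gamma_i$ joins two different blobs, so $\ell_i+2t_k\ge s_k=L_kt_k$. Since $6t_{k-1}\le t_k$, we get
\[
a_{k-1}|\gamma_i|\ge(\ell_i+2t_k)-3t_k\ge(1-3/L_k)(\ell_i+2t_k).
\]
Adding up the pieces and the jumps gives $d(u,v)\le a_k|\gamma|+6t_{k-1}+2t_k\le a_k|\gamma|+3t_k$.
\end{proof}

Start with $F=\emptyset$ and $S=V\setminus(T_0\cup T_1)$, and draw $\phi$ from the measure in~\eqref{eq:Z} with $m$ free. Its value $\Delta$ on $T_1$ has law proportional to $Z$. Independently of $\phi$, give each vertex one uniform \emph{coin} of level $0$, and $J_k$ uniform coins of level $k$ for each $k\ge1$. These will serve as $\xi$ in Lemma~\ref{lem:erase}. A coin is \emph{bad} if it exceeds $1-\epsilon$, where $\epsilon=7M^2\kappa$.

\medskip\noindent\emph{Level $0$.} Visit the vertices $v\in S$ in a fixed order. If no edge at $v$ is frozen, apply Lemma~\ref{lem:erase} with $Q=\{v\}$, with $b$ the indicator of $v$, and with the level-$0$ coin of $v$. On failure, freeze all edges at $v$.

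\medskip\noindent\emph{Level $k\ge1$.} Let $S_k$ be the set $S$ at the start of this level. Call $v\in S_k$ \emph{isolated} if no $u\in S_k$ has $r_k\le d(u,v)\le s_k$. Its \emph{island} is then $\{u\in S_k:d(u,v)<r_k\}$. Two isolated vertices either have the same island or are more than $s_k$ apart. For each island $Q$ in turn, choose one such isolated vertex $x$ as its center and do the following.
\begin{itemize}
\item If $B(x,t_k)$ contains a terminal, freeze all edges of this ball and delete $Q$ from $S$. The deletion does not change $\Gamma(F,S)$, because $Q$ is now joined to a terminal by frozen edges.
\item Otherwise, freeze all edges of $B(x,r_k)$. For $\rho=r_k,5r_k,\dots,5^{J_k-1}r_k$, until the first success, apply Lemma~\ref{lem:erase} to $Q$ with a new level-$k$ coin of $x$ and with
\begin{equation}\label{eq:bump}
b_v=\Big(1-\frac{d_{k-1}(v,B(x,\rho))}{\rho}\Big)_+ .
\end{equation}
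After each failure, freeze all edges of $B(x,5\rho)$. At the end, whatever the outcome, freeze all edges of $B(x,t_k)$.
\end{itemize}
In both cases $B(x,t_k)$ becomes a blob of level $k$.

\medskip
We check that Lemma~\ref{lem:erase} applies. Before and after the treatment of each island,
\begin{equation}\label{eq:invariant}
\text{every frozen edge lies in a blob or has an endpoint in $S$.}
\end{equation}
Indeed, this is true after level $0$, and the edges at an island lie in its blob.

Now consider~\eqref{eq:bump}. As $3t_{k-1}\le\rho$, Lemma~\ref{lem:metric} shows that $b$ vanishes outside $B(x,4\rho)$. So all edges with $\nabla b_e\ne0$ lie in $B(x,5\rho)\subset B(x,t_k)$. In particular, $b$ vanishes on the terminals, on the other blobs of level $k$, and on $S\setminus Q$ and its neighbors. By construction $b$ is constant on each blob of lower level. It equals $1$ on the frozen connected ball $B(x,\rho)$, which contains $Q$ and the edges at $Q$. By~\eqref{eq:invariant}, $\nabla b=0$ on $F$.

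Finally, $|\nabla b_e|\le1/\rho$ and $B(x,5\rho)$ has at most $25M^2\rho^2$ edges, so
\[
\En(b)\le25M^2 .
\]
This is the only step that needs the growth exponent to be at most $2$. At level $0$ we have $\En(b)\le M$. Thus \emph{an attempt fails only if its coin is bad}.

Once $r_k>|V|$, every vertex of $S_k$ is isolated and is deleted, so the procedure ends with $S=\emptyset$. Its \emph{record} consists of the outcomes of all attempts and all revealed gradients. Each choice depends only on the record so far, and no coin is used twice. Hence, given the final record, $\phi$ is an $(F,\emptyset)$-field. Its value on $T_1$ is still $\Delta$.

\begin{lemma}\label{lem:survive}
There are events $\calW_k(v)$, determined by the coins alone, such that $\{v\in S_k\}\subset\calW_k(v)$ and $\PP[\calW_k(v)]\le C\kappa L_k^{-42}$ for all $v$ and all $k\ge1$.
\end{lemma}

\begin{proof}
Let $\calW_1(v)$ be the event that some level-$0$ coin in $B(v,1)$ is bad. Let $\calW_{k+1}(v)$ be the event that $\calW_k(v)$ holds together with one of the following:
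\begin{itemize}
\item for some $x\in B(v,r_k)$, all $J_k$ level-$k$ coins of $x$ are bad;
\item $\calW_k(u)$ holds for some $u$ with $r_k\le d(u,v)\le s_k$.
\end{itemize}
A vertex of $S_{k+1}$ either was not isolated at level $k$, or lies in an island where all attempts failed. This gives the inclusion.

By induction, $\calW_k(v)$ depends only on coins of level below $k$ at distance less than $r_k/2$ from $v$. So it is independent of the level-$k$ coins, and of $\calW_k(u)$ when $d(u,v)\ge r_k$. For $p_k=\max_v\PP[\calW_k(v)]$ we obtain $p_1\le M\epsilon$ and
\[
p_{k+1}\le p_k\big(Mr_k^2\,\epsilon^{J_k}+Ms_k^2\,p_k\big).
\]
Choose $\kappa_0$ so that $M\epsilon\le L_1^{-42}$. Then $\epsilon^{J_k}\le L_k^{-42}$. If $p_k\le L_k^{-42}$, the bracket is at most $2ML_k^{-22}\le L_k^{-21}$. Since $L_{k+1}\le L_k^{3/2}$, this gives $p_{k+1}L_{k+1}^{42}\le p_kL_k^{42}$. By induction, $p_kL_k^{42}\le M\epsilon L_1^{42}$ for all $k$.
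\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\calG$ be the event that $D(x)>12t_k$ for all $k\ge1$ and all $x\in S_k$. It is determined by the record. The coins are independent of $\Delta$, so by Lemma~\ref{lem:survive}, for every $m$,
\begin{equation}\label{eq:good}
\PP[\calG^c\mid\Delta=m]\le\sum_{k\ge1}M(12t_k)^2\cdot C\kappa L_k^{-42}\le C\kappa .
\end{equation}

Let $d_*$ be the pseudo-distance in which the edges of all blobs have length zero, and put $D_*(v)=d_*(v,T_0)+d_*(v,T_1)$. We claim that on $\calG$,
\begin{equation}\label{eq:Dstar}
D(v)\le5D_*(v)\qquad\text{for all }v.
\end{equation}
Take a walk from $T_0$ through $v$ to $T_1$ of $d_*$-length $D_*(v)$. If it uses no edge of a blob, the claim is clear. Otherwise let $k$ be the highest level of a blob whose edges it uses. By Lemma~\ref{lem:metric}, every $u$ on the walk has $D(u)\le2D_*(v)+6t_k$. Hence the center $x$ of that blob has $D(x)\le2D_*(v)+8t_k$. On $\calG$ this forces $t_k<D_*(v)/2$, and~\eqref{eq:Dstar} follows by taking $u=v$.

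On $\calG$ define $g_v=d_*(v,T_0)/D_*(v)$. It equals $0$ on $T_0$ and $1$ on $T_1$. By~\eqref{eq:invariant} all frozen edges lie in blobs, so $g\in\Gamma(F,\emptyset)$. For adjacent $u,v$ we have $|g_u-g_v|\le1/D_*(v)$, whence
\[
\En(g)\le\Lambda:=25M\sum_vD(v)^{-2}.
\]
By~\eqref{eq:concave},
\[
e^{-H(\phi)}\le e^{\kappa\Lambda/2}\,\big(e^{-H(\phi-g)}\,e^{-H(\phi+g)}\big)^{1/2}.
\]
Translation by $\pm g$ preserves the coset and its Haar measure, and changes $\Delta$ by $\pm1$. Let $P_*$ be the law of $\Delta$ given the record. Integrating over $\{\Delta=m\}$ and using Cauchy--Schwarz, we get on $\calG$
\[
P_*(m)\le e^{\kappa\Lambda/2}\sqrt{P_*(m-1)P_*(m+1)} .
\]
Now average over the record, apply Cauchy--Schwarz again, and use~\eqref{eq:good}:
\[
(1-C\kappa)\,\PP[\Delta=m]\le\PP[\Delta=m,\ \calG]\le e^{\kappa\Lambda/2}\sqrt{\PP[\Delta=m-1]\,\PP[\Delta=m+1]}.
\]
Squaring gives the theorem. \qed

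\section{General version: cyclic labels and distant boundaries}\label{sec:general}

We first allow labels in $\ZZ_q$. The weights are then functions on $\ZZ_q$, and the sum in~\eqref{eq:Z} runs over $\ZZ_q^V$.

\begin{proposition}\label{prop:cyclic}
Theorem~\ref{thm:main} holds for labels in $\ZZ_q$, provided that $q^{-2}\le\kappa\le\kappa_0$.
\end{proposition}

\begin{proof}
We write the model as a mixture of integer models. Let
\[
\chi(x)=\frac1{1+e^{-x/q}}-\frac1{1+e^{1-x/q}}=\frac{(e-1)e^{-x/q}}{(1+e^{-x/q})(1+e^{1-x/q})}.
\]
The first formula gives $\sum_{j\in\ZZ}\chi(x+qj)=1$, and the second gives $(-\log\chi)''\le1/(2q^2)$. So $\tilde w_e=w_e\chi$ is a summable weight on $\ZZ$, of curvature at most $2\kappa$, whose periodization is $w_e$.

Give weight $\prod_e\tilde w_e(z_e)$ to every $z\in\ZZ^E$ that is congruent modulo $q$ to $\nabla x$ for a labeling $x$ satisfying the boundary conditions. Such a $z$ determines $x$, and the induced law of $x$ is that of the $\ZZ_q$ model. Condition on the coset $z^0+\{\nabla\phi\}$ containing $z$, where $\phi$ ranges over integer labelings that vanish on $T_0$ and are constant on $T_1$. Then $x=x^0+\phi\bmod q$ for a fixed $x^0$, and $\phi$ follows the integer model with weights $\tilde w_e(z^0_e+\cdot)$. It remains to apply Theorem~\ref{thm:main} and to recall that shifts, periodization and mixtures preserve curvature bounds.
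\end{proof}

Small curvature forces a distribution to spread out. Write $\hat P(t)=\sum_mP(m)e^{itm}$.

\begin{lemma}\label{lem:fourier}
Let $P$ be a distribution on $\ZZ$ with curvature at most $\delta\le1/5$. For $0<|t|\le\pi$,
\[
|\hat P(t)|\le\frac{5\delta}{t^2},\qquad 1-|\hat P(t)|^2\ge\frac1{60}\min\Big\{1,\frac{t^2}\delta\Big\},\qquad \Var(P)\ge\frac1{60\delta}.
\]
The first bound also holds for distributions on $\ZZ_q$, with $t\in\frac{2\pi}q\ZZ$.
\end{lemma}

\begin{proof}
By AM--GM, $P(m-1)-2P(m)+P(m+1)\ge-\delta P(m)$. These second differences sum to zero, so their $\ell^1$ norm is at most $2\delta$. Hence $(2-2\cos t)|\hat P(t)|\le2\delta$, which gives the first bound.

In particular $|\hat P(t)|\le1/2$ when $\sqrt{10\delta}\le|t|\le\pi$. For smaller $t$, choose an integer $j$ with $\sqrt{10\delta}\le j|t|\le2\sqrt{10\delta}$. Apply $1-\cos jx\le j^2(1-\cos x)$ to the difference of two independent samples from $P$. This gives $1-|\hat P(t)|^2\ge3/(4j^2)\ge t^2/(60\delta)$. Finally, $1-|\hat P(t)|^2\le t^2\Var(P)$.
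\end{proof}

Now let $G$ be any graph of $M$-quadratic growth, possibly infinite. Let $o$ be a vertex, and suppose that some vertex lies at distance $n\ge2$ from it. Fix arbitrary labels at all vertices not in $B(o,n-1)$. Draw the labels in $B(o,n-1)$ with probability proportional to $\prod_ew_e(\nabla\phi_e)$, where the product runs over the edges meeting this ball.

\begin{theorem}\label{thm:point}
Let the labels lie in $\ZZ$, and let all weights be summable with curvature at most $\kappa\le\kappa_0$. Then
\[
\Var(\phi_o)\ge\frac c\kappa\log n,\qquad\qquad \big|\EE\,e^{it\phi_o}\big|\le n^{-c\min\{1,\,t^2/\kappa\}}\quad\text{for }|t|\le\pi .
\]
The second bound also holds for labels in $\ZZ_q$ and $t\in\frac{2\pi}q\ZZ$, provided that $q^{-2}\le\kappa\le\kappa_0$.
\end{theorem}

\begin{proof}
The mixture in the proof of Proposition~\ref{prop:cyclic} reduces $\ZZ_q$ to $\ZZ$. Let $J=\lfloor\log_2n\rfloor$ and $\Sigma_j=\{v:d(o,v)=2^j\}$ for $0\le j\le J$, and pick $v_j\in\Sigma_j$. Condition on all labels at distance at least $2^J$, and on the label differences within each $\Sigma_j$. The weight then factorizes over the annuli between consecutive spheres. So $\phi_o-\phi_{v_0}$ and the increments $\Delta_j=\phi_{v_j}-\phi_{v_{j+1}}$, $0\le j<J$, are independent.

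By Remark~\ref{rem:shift}, $\Delta_j$ has the two-terminal law~\eqref{eq:Z} for the $j$th annulus, with terminals $\Sigma_{j+1}$ and $\Sigma_j$. Components that do not meet both spheres contribute a constant factor and can be discarded. The annulus has at most $4M\cdot4^j$ vertices, and all of them have $D(v)\ge2^j$. Theorem~\ref{thm:main}, with $4M$ in place of $M$, shows that the law of $\Delta_j$ has curvature at most $C\kappa$.

Apply Lemma~\ref{lem:fourier} to each of the $J$ increments. Add the variances, multiply the characteristic functions, and average over the conditioning.
\end{proof}

\section{Applications to reconstruction problems}\label{sec:app}

We begin with two models from statistical mechanics. The second supplies the lower bounds needed for synchronization and for the surface code.

\subsection{Integer labels and height functions}

With a flat prior on integer labels and additive noise of density $p$, the posterior has weights $w_e(x)=p(Y_e-x)$. If $(-\log p)''\le\kappa\le\kappa_0$, Theorem~\ref{thm:point} shows that the posterior variance is at least $c\kappa^{-1}\log n$ for every value of the observations. Without observations the same theorem reads as follows.

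\begin{corollary}\label{cor:height}
Let $U:\ZZ\to\RR$ satisfy $U(x+1)-2U(x)+U(x-1)\le1$ for all $x$. Let $\beta\le\kappa_0$ be such that $e^{-\beta U}$ is summable. On any infinite connected graph of $M$-quadratic growth, the height function with energy $\beta\sum_eU(\nabla\phi_e)$ satisfies $\Var(\phi_o)\ge c\beta^{-1}\log n$, for all boundary values at distance $n$.
\end{corollary}

This covers $U(x)=|x|^p/2$ for $0<p\le2$, including the discrete Gaussian and solid-on-solid models, as well as asymmetric and non-convex potentials. For the discrete Gaussian on $\ZZ^2$ with zero boundary values, the order $\beta^{-1}\log n$ is exact. On $\ZZ^3$ that model has bounded variance at every temperature, so a growth condition is necessary.

\subsection{Flows and the Kosterlitz--Thouless transition}

Consider two planar networks, for $n\ge2$.
\begin{itemize}
\item The \emph{square} $R_n$ is the grid on $\{0,\dots,n\}\times\{1,\dots,n\}$, without the edges inside its first and last columns. The first column is the sink and the last column is the source.
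\item The \emph{box} is the grid on $\{-n,\dots,n\}^2$, without the edges along its boundary. The boundary is the sink and the origin $o$ is the source.
\end{itemize}
Let $W$ be an even positive weight, either on $\ZZ_q$ or summable on $\ZZ$. Let $Z^*(m)$ be the sum of $\prod_eW(j_e)$ over all flows $j$ of total strength $m$ from the source to the sink.

Flows describe spin models. Take angles $\theta_v$, in $\frac{2\pi}q\ZZ_q$ or on the circle respectively, with edge weight $\sum_jW(j)e^{ij\nabla\theta_e}$. Let $\theta$ vanish on the sink and take a common value $\theta_*$ on the source. Expanding the edge weights and summing over the angles gives
\begin{equation}\label{eq:dual}
\EE\cos\theta_*=Z^*(1)/Z^*(0).
\end{equation}

\begin{proposition}\label{prop:flow}
Let $W$ have curvature at most $\kappa\le\kappa_0$, with $\kappa\ge q^{-2}$ in the cyclic case. Then $Z^*(1)/Z^*(0)\ge e^{-C\kappa}$ in the square, and $Z^*(1)/Z^*(0)\ge n^{-C\kappa}$ in the box.
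\end{proposition}

\begin{remark}
The Villain model has $W(j)=e^{-j^2/(2\beta)}$. So for large $\beta$ we get $\EE\cos\theta_o\ge n^{-C/\beta}$, which is the Kosterlitz--Thouless lower bound of~\cite{FS} with a different constant in the exponent.
\end{remark}

\begin{proof}
Since $W$ is even, $Z^*(1)=Z^*(-1)$. So it suffices to bound the curvature of $Z^*$.

In the square, a flow of strength $m$ is the rotated gradient of a function on the faces which equals $0$ below the square and $m$ above it. Thus $Z^*$ is the function~\eqref{eq:Z} for a rotated copy of $R_n$. There $D(v)=n$ and $|V|\le2n^2$, so Theorem~\ref{thm:main} or Proposition~\ref{prop:cyclic} applies.

In the box, a flow of strength $m$ is $m$ times the unit flow along the positive horizontal half-axis, plus the rotated gradient of a function $h$ on the unit squares. We fix $h$ on one unit square just below this half-axis. Let $T_0$ be the set of all unit squares just below it. Create a copy of each, forming a set $T_1$, and move the lower end of each dual edge crossing the half-axis to the corresponding copy. With a suitable sign convention, the values on $T_1$ are those on $T_0$ plus $m$. By Remark~\ref{rem:shift}, $Z^*$ is then a sum, over the values of $h$ on $T_0$, of functions of the form~\eqref{eq:Z}.

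The new graph has quadratic growth. A walk in it from $T_0$ to $T_1$ starts next to the positive half-axis and must cross the negative one. Hence $D(v)\ge c(1+|v|)$, where $|v|$ is the Euclidean distance from $o$. So $|\{D\le r\}|\le Cr^2$ and $\sum_vD(v)^{-2}\le C\log n$. Each summand has curvature at most $C\kappa\log n$, and therefore so does $Z^*$.
\end{proof}

\subsection{Group synchronization over $\ZZ/q\ZZ$}

Let the labels $X_v$ be i.i.d.\ uniform on $\ZZ_q$. Given the labels, let the observations $Y_e$ be independent, with positive densities $p_e(\,\cdot\mid\nabla X_e)$. The impossibility result needs no structure beyond volume growth.

\begin{corollary}\label{cor:sync}
Let $G$ have $M$-quadratic growth. Suppose that $x\mapsto p_e(y\mid x)$ has curvature at most $\kappa$ for all $e$ and $y$, where $q^{-2}\le\kappa\le\kappa_0$. If $n\ge2$ and all vertices of $A$ are at distance at least $n$ from $o$, then
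\[
I(X_o;X_A,Y_E)\le q\,n^{-c/(\kappa q^2)} .
\]
In particular, the difference of two labels cannot be guessed better than at random as their distance grows.
\end{corollary}

\begin{proof}
We may take $A$ to be the complement of $B(o,n-1)$. If no vertex lies at distance $n$, the information is zero by symmetry. Otherwise Theorem~\ref{thm:point} applies to the posterior. It bounds each nontrivial Fourier coefficient of the posterior of $X_o$ by $n^{-c/(\kappa q^2)}$. The Kullback--Leibler divergence from the uniform law is at most the $\chi^2$-divergence, which is the sum of the squared moduli of these coefficients.
\end{proof}

Now take $G=\ZZ^2$ and $Y_e=\nabla X_e+N_e\bmod q$, where the $N_e$ are i.i.d.\ $\mathcal N(0,\sigma^2)$. Put
\[
I_n=I(X_o;X_{A_n},Y_E),\qquad A_n=\ZZ^2\setminus(-n,n)^2 .
\]

\begin{theorem}\label{thm:three}
There are absolute constants $c,C>0$ such that for all $q\ge2$ and $n\ge2$:
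\begin{enumerate}
\item if $\sigma\le c$, then $I_n\ge c$;
\item if $C\le\sigma\le cq$, then $\ \frac12\,n^{-C\sigma^2/q^2}\le I_n\le q\,n^{-c\sigma^2/q^2}$;
\item if $\sigma\ge q$, then $I_n\le2^{-n}\log q$.
\end{enumerate}
\end{theorem}

\begin{remark}
For large $q$, the onset of recovery and the onset of exponential decay are therefore distinct transitions, at $\sigma\asymp1$ and $\sigma\asymp q$. The bound of~\cite{PW} locates the second up to a constant factor and misses the first by a factor of order $q$. Our constants are poor, so the middle range is nonempty only for very large $q$. We do not determine the smallest such $q$, nor the exact transition points.
\end{remark}

\begin{proof}
The likelihoods are periodized Gaussians, so they have curvature at most $\sigma^{-2}$. The upper bound in the second claim is thus Corollary~\ref{cor:sync}.

For the third claim, Poisson summation shows that the noise density on $\RR/q\ZZ$ is at least $9/10$ times the uniform density. Each edge channel therefore has contraction coefficient at most $1/10$. By \cite[Theorem~2]{PW}, $I(X_o;X_{A_n}\mid Y_E)$ is at most $\log q$ times the probability that $o$ is connected to $A_n$ when edges are open independently with probability $1/10$. That probability is at most $4\cdot3^{n-1}10^{-n}\le2^{-n}$. Also $I(X_o;Y_E)=0$ by symmetry.

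For the lower bounds, work in the box and subtract the known boundary labels. Let $\calL$ be the group of $z\in\ZZ^E$ that are congruent modulo $q$ to $\nabla x$ for a labeling $x=x(z)$ vanishing on the boundary. The observations determine $N$ modulo $\calL$. Lemma~\ref{lem:decoder} in Appendix~\ref{app:decoder} gives an estimate $\hat N$ such that $z=N-\hat N\in\calL$ has law proportional to $\prod_e\lambda(z_e)$, with $\lambda(k)=e^{-k^2/(8\sigma^2)}$. Define $\hat X$ by $\nabla\hat X=Y-\hat N\bmod q$. Then $\hat X-X=x(z)$.

So $\frac{2\pi}q(\hat X-X)$ is a spin model as in~\eqref{eq:dual}, with the weight $W$ in~\eqref{eq:W}. This weight has curvature at most $16\pi^2\sigma^2/q^2$. For $1\le\sigma\le cq$, Proposition~\ref{prop:flow} gives
\[
\EE\cos\tfrac{2\pi}q(\hat X_o-X_o)\ge n^{-C\sigma^2/q^2}.
\]
This expectation would vanish if $\hat X_o$ and $X_o$ were independent. Pinsker's inequality and data processing give the lower bound in the second claim.

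The first claim is a Peierls estimate. Call two edges adjacent if they lie on a common unit square. Membership in $\calL$ is a condition on each unit square separately. So the restriction of $z$ to a connected component of its support lies in $\calL$, and can be deleted from $z$. Hence a given set of $\ell$ edges is such a component with probability at most $(\sum_{k\ne0}\lambda(k))^\ell$.

If $x(z)_o\ne0$, some component meets both horizontal half-axes. There are at most $C^\ell$ connected sets of $\ell$ edges that do so. Thus $\PP[\hat X_o=X_o]\ge9/10$ for small $\sigma$, and Pinsker's inequality applies again.
\end{proof}

\subsection{The qudit surface code}

The planar surface code of distance $n$ has a $q$-level system on each edge of the square $R_n$; see~\cite{DKLP} for $q=2$. A shift error is a vector $N\in\ZZ_q^E$. Its syndrome determines $N$ up to a gradient $\nabla x$, where $x$ vanishes on the first column and takes a common value $\Delta$ on the last. A correction $\hat N$ succeeds if $N-\hat N$ is such a gradient with $\Delta=0$.

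Let the $N_e$ be i.i.d.\ reductions modulo $q$ of integers with law $p(k)\propto e^{-|k|/\sigma}$. Let $P_n(\sigma)$ be the success probability of the best decoder. A sharp threshold would mean that $P_n(\sigma)$ tends to $1$ below some noise level, and to the guessing probability $1/q$ above it.

\begin{theorem}\label{thm:code}
There are absolute constants $c,C>0$ such that for $C\le\sigma\le cq$ and all $n\ge2$,
\[
\frac c\sigma\le P_n(\sigma)\le\frac C{\sqrt\sigma}.
\]
In particular, for large $q$ there is an interval of noise levels on which $2/q\le P_n(\sigma)\le1/2$ at every code distance.
\end{theorem}

\begin{proof}
Let $y$ be a representative of the observed syndrome. The posterior law $P$ of the logical class is proportional to the function $Z$ for $R_n$, with weights $w_e(x)=\sum_jp(y_e-x+qj)$. These have curvature at most $2/\sigma$. By Proposition~\ref{prop:cyclic}, $P$ has curvature at most $C/\sigma$. Fourier inversion and Lemma~\ref{lem:fourier} give
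\[
\max_mP(m)\le\frac1q+\frac2q\sum_{j\ge1}\min\Big\{1,\frac{Cq^2}{\sigma j^2}\Big\}\le\frac C{\sqrt\sigma}.
\]

For the lower bound, apply Lemma~\ref{lem:decoder} to the group of integer vectors with zero syndrome. The residual error is a spin model as in~\eqref{eq:dual}. By Appendix~\ref{app:decoder}, its weight $W$ has curvature at most $64\pi^2\sigma^2/q^2$. Proposition~\ref{prop:flow} shows that its logical class $\Delta\in(-q/2,q/2]$ satisfies
\[
\frac8{q^2}\,\EE\Delta^2\le1-\EE\cos\frac{2\pi\Delta}q\le\frac{C\sigma^2}{q^2}.
\]
By Chebyshev's inequality, some value of $\Delta$ has probability at least $c/\sigma$. The decoder that also corrects this fixed logical shift succeeds with that probability.
\end{proof}

\appendix

\section{A decoder for some additive channels}\label{app:decoder}

Let $p$ be a positive density on $\RR$ or on $\ZZ$. For $k\in\ZZ$, let $\lambda(k)=\int\sqrt{p(y)p(y-k)}\,dy$ be its Bhattacharyya coefficient, where the integral is a sum in the discrete case. Assume that $\lambda$ is summable, and that for each $k$ there is a probability measure $\nu_k$ with
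\begin{equation}\label{eq:mid}
\sqrt{p(y)p(y-k)}=\lambda(k)\,(p*\nu_k)(y).
\end{equation}

\begin{lemma}\label{lem:decoder}
Let $E$ be finite, let $N$ have i.i.d.\ coordinates of density $p$, and let $\calL\subset\ZZ^E$ be a subgroup. From $N$ modulo $\calL$ one can produce a randomized estimate $\hat N$ such that $N-\hat N$ lies in $\calL$ and has law proportional to $\prod_e\lambda(z_e)$.
\end{lemma}

\begin{proof}
Put $\psi(y)=\prod_e\sqrt{p(y_e)}$. The decoder draws $z^*\in\calL$ from the stated law, and then draws $K$ with independent coordinates $K_e\sim\nu_{z^*_e}$. By~\eqref{eq:mid}, $N'=N+K$ has density proportional to $\psi(y)\sum_{z\in\calL}\psi(y-z)$.

The decoder knows the coset $N'+\calL$, and draws $N''$ from it with probabilities proportional to $\psi$. The pair $(N',N'-N'')$ then has density proportional to $\psi(y)\psi(y-z)$. Integrating over $y$ leaves $\prod_e\lambda(z_e)$. Take $\hat N=N''-K$.
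\end{proof}

When $\calL$ consists of gradients modulo $q$, the error is a spin model whose edge weight is the periodization of $\lambda$. Its dual weight is
\begin{equation}\label{eq:W}
W(j)=\sum_{k\in\ZZ}\lambda(k)e^{2\pi ijk/q}.
\end{equation}

\emph{Gaussian noise.} Here $\lambda(k)=e^{-k^2/(8\sigma^2)}$, and $\nu_k$ is the point mass at $k/2$. By Poisson summation, $W$ is proportional to the periodization of $e^{-8\pi^2\sigma^2j^2/q^2}$. So it has curvature at most $16\pi^2\sigma^2/q^2$.

\emph{Two-sided geometric noise.} Let $p(y)\propto a^{|y|}$ on $\ZZ$, with $a=e^{-1/\sigma}$. The operator
\[
(\mathcal Df)(y)=(1+a^2)f(y)-af(y-1)-af(y+1)
\]
maps $p$ to $(1-a)^2\delta_0$. The function $f(y)=\sqrt{p(y)p(y-k)}$ is constant between $0$ and $k$, and decays with ratio $a$ outside this interval. Hence $\mathcal Df\ge0$, and $f=(1-a)^{-2}\,p*\mathcal Df$ gives~\eqref{eq:mid}.

Since $\lambda=\sqrt p*\sqrt p$, we have $W(j)\propto u(2\pi j/q)^{-2}$, where $u(t)=1-2\sqrt a\cos t+a$. Now
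\[
(\log u)''\le\frac{u''}u\le\frac{2\sqrt a}{(1-\sqrt a)^2}\le8\sigma^2 .
\]
So $W$ has curvature at most $64\pi^2\sigma^2/q^2$.

\section{Comparison with~\cite{FS} and later work}\label{app:compare}

Fr\"ohlich and Spencer proved delocalization for the discrete Gaussian and solid-on-solid models on $\ZZ^2$, and established the intermediate phase of the clock model without disorder; see~\cite{KP} for an exposition. They expand the integrality constraints in Fourier series, regroup the terms into a convex combination of neutral charge configurations, and use complex translations. Our proof shares their plan of reaching a convex combination scale by scale: erasing a constraint corresponds to making a group of charges neutral. It differs in working with couplings of real fields, which is why a one-sided bound on second differences suffices.

The closest results we know build on their expansion, on $\ZZ^2$. Garban and Sep\'ulveda~\cite{GS} treated Gaussian weights with arbitrary shifts. They introduced the statistical interpretation, and the Gaussian case on $\ZZ^2$ of our bound for integer labels is essentially theirs. Ott and Schweiger~\cite{OS} proved logarithmic delocalization for the potentials $|x|^p$, $0<p\le2$, uniformly in the boundary values. Theorem~\ref{thm:point} extends both statements to all weights of small curvature and all graphs of quadratic growth. For finite-range Gaussian interactions, Bauerschmidt, Park and Rodriguez~\cite{BPR} identify the scaling limit, which is much finer information than we obtain.

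A second approach uses level-set percolation and correlation inequalities~\cite{Lam,AHPS,vEL}. It gives far better explicit temperatures, but relies on planarity and on symmetry of the potential. A posterior distribution lacks this symmetry. In the other direction, our hypothesis excludes hard-core and super-quadratic potentials, some of which that approach covers.

Several ingredients are borrowed. Comparison with an erasure model comes from~\cite{PW}. The decomposition into islands goes back to G\'acs~\cite{Gacs}; we follow the form in~\cite{DRS}. Spin waves that are flat on a sparse random set of edges appear in the Mermin--Wagner arguments of~\cite{ISV,MP}. The pair measure in Lemma~\ref{lem:decoder} is closely related to the correlated-disorder model that Nishimori~\cite{Nis} maps to a pure ferromagnet. The lemma uses the fact that a decoder can generate this disorder by adding noise to its own input.

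\end{document}
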